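\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\operatorname{H}}\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\pr}{\operatorname{pr}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\begin{document}
\title[Free Groups, Transgression and Modular Forms]{Automorphisms of Free Groups, Transgression and Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

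\begin{abstract}
We construct cohomology classes of $\GL_n(\Z)$ by transgression and show that they survive in $\Out(F_n)$. For $n$ odd, the top rational cohomology of $\Out(F_n)$ is at least as large as the space of cusp forms of weight $n-1$. This disproves the Church--Farb--Putman stability conjecture for $\Aut(F_n)$. The same construction detects the Morita classes.
\end{abstract}
\maketitle

\section{Introduction}
Let $F_n$ be the free group of rank $n$. The groups $\Out(F_n)$ and $\Aut(F_n)$ have virtual cohomological dimensions $2n-3$ and $2n-2$, and their rational cohomology is finite-dimensional \cite{CuV}. How large is this cohomology near the top degree? Church, Farb and Putman proposed an answer.

\medskip\noindent
{\bf Conjecture} \cite[Conjecture 12]{CFP} : For each $i\ge0$, the group $\HH^{2n-2-i}(\Aut(F_n);\Q)$ is independent of $n$ once $n$ is sufficiently large compared to $i$.
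\medskip

In a fixed positive degree the rational cohomology vanishes for large $n$ \cite{Gal}. The Euler characteristic shows that there is a great deal of unstable cohomology, but does not say in which degrees it lies \cite{BV}. A computer calculation gives $\HH^{11}(\Out(F_7);\Q)=\Q$ \cite{Bar}, and we know of no other $n$ for which the top group had been shown to be nonzero. Candidates for classes near the top degree are plentiful. Morita constructed classes $\mu_k\in\HH_{4k}(\Out(F_{2k+2});\Q)$ and conjectured that they are nonzero \cite{Mor}. This was verified for $k\le3$ \cite{Mor,CoV,Gray}. Further candidates, some built from modular forms, appear in \cite{CHKV,Con}. The difficulty is to find cocycles which detect them.

Higher torsion has been connected with this problem before. Igusa used it to show that the Borel classes pull back to zero under $p:\Out(F_n)\to\GL_n(\Z)$ \cite{Igu}. Morita, Sakasai and Suzuki suggested that a resulting secondary class detects $\mu_k$ \cite{MSS}.

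Our cocycles resemble Lott's analytic torsion form \cite{Lott}, which extends that of \cite{BL}. They share two features with it. The first is that a metric identifies a flat bundle with its dual, without respecting the flat structures, and that one obtains a secondary form by integrating a characteristic form over the rescalings of this identification. The second is that one keeps the components of positive degree along an auxiliary torus, as in \cite[Section 7.1]{Lott}, so that the invariant has coefficients in the cohomology of the torus. We use a Thom form in place of the Chern character. In place of a flat differential we use integral vectors and covectors whose pairing has determinant $\pm d\neq0$.

This gives classes $Z^n_d$ on $\GL_n(\Z)$, one for each $d\ge1$, which behave like Fourier coefficients. Let $M_k$ and $S_k$ be the spaces of modular forms and cusp forms of weight $k$ for $\SL_2(\Z)$.

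\begin{theorem}\label{main}
Let $n\ge6$. If $n$ is odd then the image of
\[
p^*:\HH^{2n-3}(\GL_n(\Z);\Q)\longrightarrow\HH^{2n-3}(\Out(F_n);\Q)
\]
has dimension at least $\dim S_{n-1}$. If $n$ is even then the image of $p^*$ in $\HH^{2n-4}(\Out(F_n);\Q)$ has dimension at least $\dim M_n$.
\end{theorem}

\begin{corollary}\label{cor}
The top group $\HH^{2n-3}(\Out(F_n);\Q)$ is nonzero for $n=13$ and for every odd $n\ge17$, and its dimension is unbounded. The Conjecture is false for $i=1$ and for $i=2$.
\end{corollary}

By Kontsevich's theorem \cite{Kon}, it follows that the stable Lie algebra of symplectic derivations of the free Lie algebra has infinite-dimensional abelianization. The case $d=1$ of the construction gives the following.

\begin{theorem}\label{morita}
For $k\ge2$, the image of $\mu_k$ in $\HH_{4k}(\GL_{2k+2}(\Z);\Q)$ is nonzero. Hence all of the Morita classes are nonzero.
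\end{theorem}

Several ingredients come from earlier work. Intersecting Levi cycles with unipotent cycles goes back to Ash and Ash--Borel \cite{Ash,AB}. For $d=1$ our restriction formulas are close to the coproducts in \cite{AMP,BCGP}. Theorem \ref{morita} uses only this case. It is the elementary part of the paper, and may well have been noticed independently. Transgressed Thom forms for $\GL_n(\Z)$ appear in \cite{BCG}, and Branchereau \cite{Bra} showed that those attached to one vector and one covector have a modular generating series. The subgroup of $\Out(F_n)$ that we use comes from a self-gluing in the sense of \cite{CHKV}. Conant compared the top twisted cohomology of $\Out(F_3)$ with that of $\GL_3(\Z)$ \cite{Con}. The new steps are the use of rank-two data with $d>1$, the calculation of their restrictions, and the passage to $\Out(F_n)$.

The paper is arranged as follows. In Section \ref{forms} we define the transgression forms and the classes $Z^n_d$. In Section \ref{parabolic} we restrict them to parabolic subgroups, first to rank three and then to rank two, where they become the Hecke translates of one modular symbol. In Section \ref{graphs} we show that the twisted cohomology of $\GL_3(\Z)$ injects into that of $\Out(F_3)$. In Section \ref{free} we prove the results stated above.

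We obtain only lower bounds. In particular, we do not account for the class in $\HH^{11}(\Out(F_7);\Q)$, and we say nothing about the Eisenstein classes of \cite{CHKV}.

\section{Transgression Forms}\label{forms}
This section attaches a closed form to a collection of flat sections of a flat bundle and of its dual. Summing over integral sections gives cohomology classes of $\GL_r(\Z)$. From now on, cohomology has real coefficients unless we say otherwise.

\subsection{Families of Cycles}\label{cycles}
Let a discrete group $\Gamma$ act smoothly and properly on a contractible manifold $Y$. Let $E$ be a finite-dimensional real $\Gamma$-module. Then $\HH^*(\Gamma;E)$ is the cohomology of the $\Gamma$-invariant $E$-valued forms on $Y$.

\begin{definition}
A symbol of codimension $c$ is an expression $[D]\otimes P$, where $D\subset Y$ is a closed cooriented submanifold of codimension $c$ and $P\in E$. It is unchanged if we reverse both the coorientation and the sign of $P$. A cycle is an equivariant family of symbols $[D_\delta]\otimes P_\delta$, indexed by a $\Gamma$-set, such that $\{D_\delta\}$ is locally finite.
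\end{definition}

Put $\mathcal D=\bigcup_\delta D_\delta$. Cohomology with supports in $\mathcal D$ vanishes below degree $c$. Hence in degree $c$, the equivariant cohomology with supports in $\mathcal D$ is $\HH^c_{\mathcal D}(Y;E)^\Gamma$. The sum of the Thom classes lies in this group. Forgetting supports gives a class
\[
\sum_\delta\,[D_\delta]\otimes P_\delta\in\HH^c(\Gamma;E).
\]
We use the following standard properties of Thom classes.
\begin{enumerate}
\item The class is natural in $E$. Symbols with $P_\delta=0$ can be discarded.
\item Let $\Gamma'\subset\Gamma$ act properly on a contractible manifold $Y'$, and let $f:Y'\to Y$ be equivariant and transverse to each $D_\delta$. Then the restriction of the class to $\Gamma'$ is $\sum[f^{-1}D_\delta]\otimes P_\delta$.
\item The class is represented by $\sum\Theta_\delta\otimes P_\delta$, for any equivariant family of Thom forms $\Theta_\delta$ with locally finite supports.
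\item If $Y$ has an invariant orientation, the class pairs with a closed $E^*$-valued form of compact support on $Y/\Gamma$ by integration over the $D_\delta$, with one term for each orbit.
\end{enumerate}

\subsection{A Flat Bundle and its Dual}
Put $L=\Z^r$ and $V=\R^r$. Let $X_r$ be the cone of positive-definite quadratic forms on $V$. The trivial flat bundle over $X_r$ with fiber $V$ has a tautological metric $h$, which we also regard as an isomorphism $V\to V^*$. A covector $w$ is a flat section of $V^*$. We will compare the section $h^{-1}w$ of $V$ with the rescalings of a flat section.

\begin{definition}
Let $d\ge1$. There are three types of data of level $d$ in $L$.
\begin{enumerate}
\item A simple datum, defined for $r=2$, is a pair $v\in L$, $w\in L^*$ with $w(v)=d$. We put $A=\Z v$ and $W=\Z w$.
\item An even datum is a primitive rank-two sublattice $A\subset L$ together with a rank-two sublattice $W\subset L^*$, not necessarily primitive, whose pairing has determinant $\pm d$. We write $w_1,w_2$ for a basis of $W$.
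\item An odd datum consists of $v_1,v_2\in L$ and $w_1,w_2\in L^*$ with $(w_i(v_j))=\operatorname{diag}(1,d)$. We let $A$ and $W$ be the lattices that they span.
\end{enumerate}
The projectors of a datum are the projector $\pi$ onto $A_\R$ along the annihilator of $W$ and, in the odd case, also $\pi_1=v_1\otimes w_1$.
\end{definition}

The projectors have entries in $d^{-1}\Z$. Only finitely many data of a given type and level have the same projectors.

Given a datum $\delta$, define its space of rescalings $\mathcal G_\delta$ as follows. In the simple and even cases it is $\Hom(W_\R,A_\R)$. In the odd case it consists of those $g\in\Hom(W_\R,A_\R)$ with $g(w_1)\in\R v_1$. Let $F_\delta(h)$ be the class of $h^{-1}|_W$ in $\Hom(W_\R,V)/\mathcal G_\delta$. In the three cases we write it as
\begin{align}
F_\delta(h)&=\det(v,h^{-1}w)\in\R,\label{Fs}\\
F_\delta(h)&=(h^{-1}w_1,\,h^{-1}w_2)\in (V/A_\R)^2,\label{Fe}\\
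F_\delta(h)&=\bigl(h^{-1}w_1,\,h^{-1}w_2,\,h^{-1}(w_1,w_2)\bigr)\in (V/A_\R)^2\oplus\R.\label{Fo}
\end{align}
We orient $(V/A_\R)^2$ by using the same orientation on both summands. The result does not depend on which one is used.

In each case $F_\delta$ is a surjective linear function of $h^{-1}$. Thus $D_\delta=F_\delta^{-1}(0)$ is a closed cooriented submanifold of codimension $1$, $2r-4$ or $2r-3$, respectively. It consists of the metrics for which the projectors of $\delta$ are self-adjoint. In the simple case we write it as $D(v,w)$.

The metric $h$ makes $\Hom(W_\R,V)$ a Euclidean bundle over $X_r$. It has a metric connection, induced from the average of the flat connection and its adjoint. Let $\mathcal U_\delta$ be the associated Thom form \cite{MQ}, taken with support in the ball of radius $1/2$.

\begin{definition}
The transgression form of $\delta$ is
\begin{equation}
\Theta_\delta=\int_{g\in\mathcal G_\delta}\bigl(h^{-1}|_W-g\bigr)^*\,\mathcal U_\delta\ \in\ \Omega^*(X_r).
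\end{equation}
The orientations are chosen to induce the given one on the quotient by $\mathcal G_\delta$.
\end{definition}

\begin{proposition}\label{theta}
The form $\Theta_\delta$ is a closed Thom form for $D_\delta$ and depends equivariantly on $\delta$. For a fixed type and level, the supports of the $\Theta_\delta$ are locally finite.
\end{proposition}
\begin{proof}
The integrand has compact support in $g$, locally uniformly in $h$. The integral of $\mathcal U_\delta$ along the subbundle $\mathcal G_\delta$ is a Thom form of the quotient bundle, and $\Theta_\delta$ is its pullback by the transverse section $F_\delta$. Equivariance is clear.

The map $h^{-1}:W_\R\to V$ is an isometric embedding. Hence on the support of $\Theta_\delta$, each unit vector of $h^{-1}W_\R$ is within $1/2$ of $A_\R$. The principal angles between these two subspaces are then at most $30^\circ$, and so $\|\pi\|_h\le2$. In the odd case the same argument applies to $\pi_1$. If $h$ stays in a compact set then only finitely many matrices over $d^{-1}\Z$ satisfy this bound.
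\end{proof}

\noindent{\bf Remark 1 :} For a simple datum, let $Q=v\wedge{}+i_w$ act on $\Lambda^*V$. Let $N$ be the number operator and put $Q_t=t^{N/2}Qt^{-N/2}$. Then $Q_t-Q_t^*$ is Clifford multiplication by $t^{1/2}v-t^{-1/2}h^{-1}w$. This is the degree-zero part of the difference $B'_t-B''_t$ in \cite[Section 5.2]{Lott}. There $Q^2=0$, and the limits $t\to0$ and $t\to\infty$ contribute boundary terms. Here $Q^2=d$. The operator is large at both ends, and it has a kernel for some $t$ exactly when $h\in D(v,w)$.

\subsection{The Classes $Z^r_d$}
Fix $n$. We use even data if $n$ is even and odd data if $n$ is odd.

\begin{definition}
For $2\le r\le n$, put
\begin{equation}
Z^r_d=\Bigl[\sum_\delta\Theta_\delta\otimes(w_1\wedge w_2)^{n-r}\Bigr]
\in\HH^*\bigl(\GL_r(\Z);\Sym^{n-r}\Lambda^2V^*\bigr),
\end{equation}
where $\delta$ runs over the data of level $d$ in $\Z^r$. The degree is $2r-4$ if $n$ is even and $2r-3$ if $n$ is odd.
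\end{definition}

For an even datum, a change of basis $\gamma$ in $W$ multiplies the coorientation by $(\det\gamma)^{r-2}$ and the coefficient by $(\det\gamma)^{n-r}$. As $n$ is even, the summand is well-defined. By Proposition \ref{theta},
\[
Z^r_d=\sum_\delta[D_\delta]\otimes(w_1\wedge w_2)^{n-r}.
\]
Note that $Z^n_d$ has trivial coefficients.

Similarly, for even $k\ge4$ and $C=\Z^2$, put
\begin{equation}
\zeta_d=\sum_{w(v)=d}[D(v,w)]\otimes w^{k-2}\in\HH^1\bigl(\SL_2(\Z);\Sym^{k-2}C_\R^*\bigr).
\end{equation}
Let $\zeta'_d$ be the part of the sum in which $v$ is primitive. Then $\zeta_d=\sum_{e|d}\zeta'_e$.

\section{Parabolic Subgroups}\label{parabolic}
Here we restrict the classes $Z^r_d$ to parabolic subgroups and compute their components along the unipotent torus. Two such steps lead from $Z^n_d$ to $\zeta_d$. We then pair $\zeta_d$ with modular forms.

\subsection{Metrics Near a Cusp}
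Let $L=S\oplus B$ be a splitting into nonzero sublattices. Put $U=\Hom(B,S)$, viewed as a unipotent subgroup of $\GL(L)$. Given metrics $h_S$ and $h_B$, an element $u\in U_\R$ and $\epsilon>0$, put
\begin{equation}\label{cusp}
h(x_S,x_B)=\epsilon\,h_S(x_S+ux_B)+h_B(x_B).
\end{equation}
For a covector $w=(w^S,w^B)$, we have
\begin{equation}\label{dual}
h^{-1}w=\bigl(\epsilon^{-1}h_S^{-1}w^S,\ h_B^{-1}(w^B-w^Su)\bigr)
\end{equation}
in the coordinates $(x_S+ux_B,\,x_B)$.

\begin{lemma}\label{short}
Given $d$, there is a smooth positive function $\epsilon(h_S,h_B)$, invariant under $\GL(S)\times\GL(B)$, with the following property. Each projector with entries in $d^{-1}\Z$ which is self-adjoint for (\ref{cusp}) preserves $S_\R$, and induces an $h_B$-self-adjoint projector on $V/S_\R=B_\R$.
\end{lemma}
\begin{proof}
Let $\lambda(h_S)$ be the least number such that $S_\R$ is spanned by lattice vectors of length at most $\lambda(h_S)$. Let $\mu(h_B)$ be the least length of a nonzero vector of $B$. These functions are continuous and invariant. Choose $\epsilon$ with $\epsilon^{1/2}\lambda(h_S)<\mu(h_B)/d$.

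A self-adjoint projector does not increase length, and a vector of $d^{-1}L$ outside $S_\R$ has length at least $\mu(h_B)/d$. Hence the projector sends a spanning set of $S_\R$ into $S_\R$. It then preserves $S_\R^\perp$, which is isometric to $(B_\R,h_B)$.
\end{proof}

With this $\epsilon$, the map $(h_S,h_B,u)\mapsto h$ is equivariant for $U\rtimes(\GL(S)\times\GL(B))$. We call it the cusp map.

Next, let $\Gamma$, $Y$ and $E$ be as in Subsection \ref{cycles}. Suppose that $\Gamma$ acts linearly on a lattice $U$, and put $T=U_\R/U$. Averaging forms on $Y\times T$ over $T$ gives
\begin{equation}
\HH^i(U\rtimes\Gamma;E)=\bigoplus_{a+q=i}\HH^a(\Gamma;\Lambda^qU_\R^*\otimes E).
\end{equation}
We call $q$ the torus degree. The filtration by $a$ is the Hochschild--Serre filtration. We identify $U$-invariant cycles on $Y\times U_\R$ with their images in $Y\times T$.

\begin{lemma}\label{torus}
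Consider a cycle $\sum[D_\delta\times\Ker\phi_\delta]\otimes P_\delta$. Here $\{D_\delta\}$ is locally finite in $Y$, and the $\phi_\delta:T\to T_\delta$ are surjective homomorphisms to oriented $q$-dimensional tori, given equivariantly. Then its class has no component of torus degree greater than $q$. The component of torus degree $q$ is $\sum[D_\delta]\otimes\phi_\delta^*\vol\otimes P_\delta$, where $\vol$ is the invariant form of total volume one.
\end{lemma}
\begin{proof}
Choose equivariantly Thom forms $\Theta_\delta$ for $D_\delta$, and $\kappa_\delta$ for the zero section of $Y\times T_\delta$. The class is represented by $\sum\Theta_\delta\wedge\phi_\delta^*\kappa_\delta\otimes P_\delta$. The average of $\kappa_\delta$ over $T_\delta$ is $\vol$ plus terms of lower torus degree.
\end{proof}

\subsection{From Rank $n$ to Rank $s$}
Take $S=\Z^s$ and $B=\Z^m$, with $s+m=n$. Then $U=S^m$, with projections $\pr_i:U\to S$. Define a linear map
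\[
\iota:\Sym^m\Lambda^2S_\R^*\to\Lambda^{2m}U_\R^*,\qquad
\iota(\omega^m)=\pr_1^*\omega\wedge\dots\wedge\pr_m^*\omega .
\]

\begin{proposition}\label{first}
Suppose that $s\ge2$ and $m\ge3$. The restriction of $Z^n_d$ to $U\rtimes\GL_s(\Z)$ has no component of torus degree greater than $2m$. Its component of torus degree $2m$ is $\pm\iota_*Z^s_d$, with a sign independent of $d$.
\end{proposition}
\begin{proof}
Fix $h_B$ so that no rational projector of $B_\R$, other than $0$ and $1$, is self-adjoint. This is possible because we need only avoid countably many submanifolds of positive codimension. We pull back by the cusp map $X_s\times U_\R\to X_n$.

Suppose that $D_\delta$ meets its image. By Lemma \ref{short}, $\pi$ induces a rational self-adjoint projector on $B_\R$. Its rank is at most $2<m$, so it is zero. Thus $A\subset S$.

A datum $\delta$ with $A\subset S$ is the same as a datum $\bar\delta$ in $S$ of the same type and level, with covectors $w_1^S,w_2^S$, together with arbitrary $w_1^B,w_2^B\in B^*$. By (\ref{dual}), the pullback of $F_\delta$ has components
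\[
\epsilon^{-1}h_S^{-1}w_i^S \bmod A_\R,\qquad h_B^{-1}(w_i^B-w_i^Su)\qquad(i=1,2).
\]
In the odd case there is the further component
\[
\epsilon^{-1}h_S^{-1}(w_1^S,w_2^S)+h_B^{-1}(w_1^B-w_1^Su,\ w_2^B-w_2^Su).
\]
Its last term vanishes to second order along $\{w_1^Su=w_1^B,\ w_2^Su=w_2^B\}$. As $w_1^S$ and $w_2^S$ are independent, the cusp map is transverse to $D_\delta$. The preimage is
\[
D_{\bar\delta}\times\{u:\ w_1^Su=w_1^B,\ w_2^Su=w_2^B\}.
\]
It has the product coorientation, up to a sign depending only on $m$ and $s$.

Summing over $w_1^B$ and $w_2^B$ gives $D_{\bar\delta}\times\Ker\phi$, where
\[
\phi:T\to(B_\R^*/B^*)^2,\qquad\phi(u)=(w_1^Su,\,w_2^Su).
\]
We have $\phi^*\vol=\pm\iota((w_1^S\wedge w_2^S)^m)$, with a sign depending only on $m$. Now apply Lemma \ref{torus}.
\end{proof}

\subsection{From Rank Three to Rank Two}
Let $n\ge6$ and put $m=n-3$. Put $k=n$ if $n$ is even and $k=n-1$ if $n$ is odd. Write $\Z^3=\Z z\oplus C$. We take $S=\Z z$ and $B=C$, so that $U=C^*$ and $U^*=C$. A covector on $\Z^3$ is written as $(j,c)$, where $j$ is its value on $z$ and $c\in C^*$. For $w\in C^*$, define $w^\perp\in C$ by $w(x)=\det(x,w^\perp)$.

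We define a linear map $R$, from the cohomology group containing $Z^3_d$ to the one containing $\zeta_d$, in three steps. First, restrict to $U\rtimes\SL(C)$. Second, apply to the coefficients the contraction $i_z:\Lambda^2(\R^3)^*\to C_\R^*$. It is equivariant, and $U$ acts trivially on its target. Third, take the component of torus degree $1$ if $n$ is even, or $2$ if $n$ is odd, and apply the map
\[
C_\R\otimes\Sym^mC_\R^*\to\Sym^{m+1}C_\R^*,\qquad w^\perp\otimes P\mapsto wP
\]
or the isomorphism $\Lambda^2C_\R\cong\R$, respectively. Put $\sigma_{k-1}(d)=\sum_{j|d}j^{k-1}$.

\begin{proposition}\label{second}
With a sign independent of $d$,
\[
R(Z^3_d)=\pm\begin{cases}
\frac12\sum_{j|d}j^{k-2}\,\zeta'_{d/j}&\text{if $n$ is even,}\\[2pt]
2\,(\zeta_d-\sigma_{k-1}(d)\,\zeta_1)&\text{if $n$ is odd.}
\end{cases}
\]
\end{proposition}
\begin{proof}
Fix $h_S$ and pull back by the cusp map $X_2\times U_\R\to X_3$. If $D_\delta$ meets its image then Lemma \ref{short} shows that each projector of $\delta$ sends $z$ to $0$ or to $z$. If $\pi z=0$ then $i_z(w_1\wedge w_2)=0$ and the symbol is discarded. Thus we need only consider data with $z\in A_\R$. By (\ref{dual}),
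\begin{equation}\label{modz}
h^{-1}(j,c)\equiv h_C^{-1}(c-ju)\mod\R z .
\end{equation}

Suppose that $n$ is even. Then $A=\Z z\oplus\Z v$ with $v\in C$ primitive. The lattice $W$ has a basis $w_1=(j,c)$, $w_2=(0,w)$ with $j>0$ and $j\,w(v)=d$. The datum determines $j$, the pair $(v,w)$ up to a common sign, and $c$ modulo $\Z w$. All such choices occur. The contracted coefficient is $(jw)^m$.

Identify $\R^3/A_\R$ with $\R$ by means of $\varphi=\det(v,\cdot)\in C^*$, and put $f=\det(v,h_C^{-1}w)$. Write
\[
c-ju=\alpha w+\beta\varphi,\qquad\beta=(c-ju)(w^\perp)/w(v).
\]
By (\ref{Fe}) and (\ref{modz}), the pullback of $F_\delta$ is
\[
\bigl(\alpha f+\beta\,h_C^{-1}(\varphi,\varphi),\ f\bigr).
\]
This is obtained from $(\beta,f)$ by a triangular matrix with positive diagonal. So the cusp map is transverse to $D_\delta$, and the preimage is
\[
D(v,w)\times\{u:\ j\,u(w^\perp)=c(w^\perp)\}.
\]
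Up to a universal sign it has the product coorientation, the second factor being cooriented by $u(w^\perp)$.

Write $w=g\,w_0$ with $w_0$ primitive and $g>0$. As $c$ runs over $C^*/\Z w$, the number $c(w_0^\perp)$ takes each integer value $g$ times. Hence the sum over $c$ gives $g$ copies of the kernel of the map $u\mapsto j\,u(w_0^\perp)\in\R/\Z$. By Lemma \ref{torus}, the contribution is
\[
[D(v,w)]\otimes jw^\perp\otimes(jw)^m .
\]
As $m+1=k-2$, summing over $j$ and over $\pm(v,w)$ gives the first formula.

Now suppose that $n$ is odd, so that $m=k-2$ is even. As $\pi_1z$ is $z$ or $0$, either $v_1$ or $v_2$ is a multiple of $z$. Interchanging the indices $1$ and $2$ reverses the coorientation given by (\ref{Fo}) and preserves $(w_1\wedge w_2)^m$. It is therefore enough to treat the case $v_1\in\Z z$ for a pairing matrix $\operatorname{diag}(e_1,e_2)$, and to subtract the answer for $(e_1,e_2)=(d,1)$ from the answer for $(1,d)$.

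Replacing $(v_1,w_1)$ by $(-v_1,-w_1)$ preserves the symbol. At the cost of a factor of $2$, we may thus assume that
\[
v_1=(e_1/j)\,z,\qquad w_1=(j,c),\qquad v_2=yz+v,\qquad w_2=(0,w).
\]
Here $j$ is a positive divisor of $e_1$, $w(v)=e_2$ and $jy+c(v)=0$. The last condition says that $c(v)\in j\Z$, and it determines $y$. The contracted coefficient is $(jw)^m$.

Put $x=h_C^{-1}(c-ju)$. The pullback of $F_\delta$ is
\[
\bigl(\det(v,x),\ \det(v,h_C^{-1}w),\ w(x)\bigr).
\]
The map $x\mapsto(\det(v,x),w(x))$ sends the oriented basis $v,w^\perp$ to $(0,e_2),(e_2,0)$, so its determinant is always negative. Hence we again have transversality. The preimage is $D(v,w)\times\{c/j\}$, with the product coorientation up to a universal sign.

If $(e_1,e_2)=(1,d)$ then $j=1$, and the points $c/j$ give the origin of $T$. The contribution is $2\zeta_d$. If $(e_1,e_2)=(d,1)$ then $v$ is primitive, and the points $c/j$ with $c(v)\in j\Z$ form a subgroup of $T$ of order $j$. The contribution is $2\sum_{j|d}j\cdot j^m\,\zeta_1$. This gives the second formula.
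\end{proof}

\subsection{Modular Forms}
Let $a_d\in M_k^*$ be the $d$-th Fourier coefficient. We use the following facts from \cite[Chapter VII]{Ser}. For even $k\ge4$, the space $M_k$ has a basis of Hecke eigenforms with $a_1=1$. One of them is the Eisenstein series $G$ with $a_d(G)=\sigma_{k-1}(d)$. The others are cusp forms $f$, which occur only for $k\ge12$. They satisfy $T_df=a_d(f)f$, and $L(f,s)$ is an absolutely convergent Euler product for $\operatorname{Re}s>1+k/2$. In particular, $L(f,k-1)\ne0$.

\begin{proposition}\label{modular}
There is a linear map
\[
\Phi:\HH^1(\SL_2(\Z);\Sym^{k-2}C_\R^*)\otimes\C\longrightarrow M_k^*
\]
such that $\Phi(\zeta_d)=a_d$ for all $d\ge1$.
\end{proposition}
\begin{proof}
For each eigenform $f$ in the basis, it is enough to give a functional whose value on $\zeta_d$ is a fixed nonzero multiple of $a_d(f)$.

For $G$, let $z$ be the first basis vector of $C$. Restrict to the unipotent group $U\cong\Z$ fixing $z$, evaluate the coefficients at $z$, and integrate over the circle $U_\R/U$. By Lemma \ref{short}, the only data that contribute have $v=(d/j)z$ and $w=(j,c)$, where $j$ is a divisor of $d$ of either sign. By (\ref{Fs}) and (\ref{dual}), the pullback of $F_\delta$ is a positive multiple of $(d/j)(c-ju)$. It is a decreasing function of $u$, so all intersections have the same sign. For each $j$ there are $|j|$ of them on the circle, with coefficient $j^{k-2}$. The value is $\pm2\sigma_{k-1}(d)$.

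Now let $f$ be a cuspidal eigenform. The cycles are invariant under scaling, so we may work on $X_2/\R_+$. We identify this with the upper half-plane by sending $\tau$ to the form $|x_1-\tau x_2|^2$. The $\Sym^{k-2}\C^2$-valued form
\[
\omega_f=f(\tau)\,(\tau,1)^{k-2}\,d\tau
\]
is closed and invariant. Near the cusp it has an invariant primitive that decays exponentially. Subtracting the differential of a cutoff of this primitive gives a form with compact support modulo $\SL_2(\Z)$. This does not change the integrals along geodesics between cusps. Our functional is the pairing with this form.

Simple data of level $d$ correspond to integer matrices $M$ of determinant $d$, namely those with columns $v$ and $w^\perp$. The cooriented geodesic $D(v,w)$ is the image of the imaginary axis under $M$. Put $J=M_{21}\tau+M_{22}$. Then $w(M\tau,1)=d\,\tau/J$, and the derivative of $\tau\mapsto M\tau$ is $d/J^2$. Hence, up to a fixed nonzero constant, the value on $\zeta_d$ is
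\begin{align*}
\sum_{M\in\SL_2(\Z)\backslash\{\det=d\}}\int_0^{i\infty}d^{k-1}J^{-k}f(M\tau)\,\tau^{k-2}\,d\tau
&=\int_0^{i\infty}(T_df)(\tau)\,\tau^{k-2}\,d\tau\\
&=a_d(f)\,\frac{i^{k-1}(k-2)!}{(2\pi)^{k-1}}\,L(f,k-1).
\end{align*}
The factor multiplying $a_d(f)$ is nonzero.
\end{proof}

\begin{corollary}\label{rank}
Let $n\ge6$. The span of $\{Z^3_d\}_{d\ge1}$ has dimension at least $\dim M_n$ if $n$ is even, and at least $\dim S_{n-1}$ if $n$ is odd.
\end{corollary}
\begin{proof}
The $a_d$ with $d\ge1$ span $M_k^*$, as a nonzero modular form of positive weight is not constant.

If $n$ is even then the families $\{R(Z^3_d)\}$ and $\{\zeta_d\}$ are both obtained from $\{\zeta'_d\}$ by triangular transformations with nonzero diagonal. They therefore have the same span, and $\Phi$ maps its complexification onto $M_n^*$.

If $n$ is odd then $\Phi R(Z^3_d)=\pm2(a_d-\sigma_{k-1}(d)a_1)$. The common kernel of these functionals is $\C G$. So they span a space of dimension $\dim M_k-1=\dim S_{n-1}$.
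\end{proof}

\section{Graphs of Rank Three}\label{graphs}
In this section we show that no twisted cohomology is lost on passing from $\GL_3(\Z)$ to $\Out(F_3)$. The reason is that the metrics on the complete graph $K_4$ form a cycle, the three-spoked wheel of Kontsevich's graph complex, which covers the space of quadratic forms with nonzero degree.

\begin{proposition}\label{transfer}
For each finite-dimensional real $\GL_3(\Z)$-module $E$, the map
\[
p^*:\HH^*(\GL_3(\Z);E)\longrightarrow\HH^*(\Out(F_3);E)
\]
is injective.
\end{proposition}
\begin{proof}
Consider the unprojectivized Outer space of marked metric graphs of rank three \cite{CuV}. It is a locally finite union of cones, on which $\Out(F_3)$ acts with finite stabilizers and finitely many orbits of cones. An oriented edge $e$ of a marked graph defines a covector $x_e$ on the first homology $\Z^3$. If the edge lengths are $\ell_e$, put $\mathcal J=\sum_e\ell_ex_e^2$. This defines an equivariant map $\mathcal J$ to $X_3$. Let $Y$ be the closed subcomplex formed by the cones of the marked graphs isomorphic to $K_4$, together with their faces.

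For $K_4$, the six forms $x_e^2$ are a basis of the quadratic forms on $\R^3$. They span Voronoi's principal cone, whose $\GL_3(\Z)$-translates give a locally finite tiling of $X_3$ \cite{Vor}. The form $\sum\ell_ex_e^2$ is positive-definite exactly when the edges of length zero form a forest. So $\mathcal J$ maps each closed six-dimensional cone of $Y$ homeomorphically onto a tile.

Let $\Gamma\subset\GL_3(\Z)$ and $\widetilde\Gamma\subset p^{-1}(\Gamma)$ be torsion-free subgroups of finite index. As $Y/\widetilde\Gamma$ has finitely many cones, the map
\[
\mathcal J:Y/\widetilde\Gamma\longrightarrow X_3/\Gamma
\]
is proper. The target is an oriented manifold, since $\gamma\in\GL_3(\Z)$ acts on quadratic forms with determinant $(\det\gamma)^{-4}=1$. Orient each six-dimensional cone so that $\mathcal J$ preserves orientation, and let $\mathcal W$ be the sum of these cones.

We claim that $\mathcal W$ is a locally finite cycle. A face of codimension one is a marked graph obtained by collapsing an edge of $K_4$. It has a four-valent vertex, joined to a second vertex by edges $a,a'$ and to a third vertex by edges $b,b'$. An edge $c$ runs from the second vertex to the third. Orient $a,a',b,b'$ away from the four-valent vertex. Then
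\[
x_a+x_{a'}=x_c=-(x_b+x_{b'}).
\]
Of the three expansions of the four-valent vertex, exactly two give $K_4$. Their new edges have covectors $\pm(x_a+x_b)$ and $\pm(x_a+x_{b'})$. We have
\begin{equation}
(x_a+x_b)^2+(x_a+x_{b'})^2=x_a^2+x_{a'}^2+x_b^2+x_{b'}^2-x_c^2 .
\end{equation}
The right side lies in the hyperplane spanned by the image of the face. Hence the two cones map to opposite sides of this hyperplane, and their contributions to $\partial\mathcal W$ cancel. This proves the claim.

All of the cones are mapped with positive orientation, so $\mathcal J_*\mathcal W=\nu\,[X_3/\Gamma]$ with $\nu>0$. For $\alpha\in\HH^*(X_3/\Gamma;E)=\HH^*(\Gamma;E)$, we have
\[
\mathcal J_*(\mathcal J^*\alpha\cap\mathcal W)=\nu\,\alpha\cap[X_3/\Gamma]
\]
in locally finite homology. By Poincar\'e duality, $\mathcal J^*$ is injective. It factors through $\HH^*(\widetilde\Gamma;E)$. Restriction from $\GL_3(\Z)$ to $\Gamma$ is also injective, and the proposition follows.
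\end{proof}

\section{Automorphism Groups of Free Groups}\label{free}
We now evaluate the classes $p^*Z^n_d$ on subgroups of $\Out(F_n)$ which preserve a free factor of rank two or three.

\subsection{Free Factors of Rank Two}
Let $n=2k+2$, and let $y,z,x_1,\dots,x_{2k}$ be a basis of $F_n$. The automorphisms which fix $y$ and $z$ and send each $x_i$ to $y^{a_i}x_iz^{b_i}$ form a group $\Z^{4k}$. By \cite{CHKV}, the Morita class $\mu_k$ is, up to a nonzero factor, the image of the fundamental class of this group.

\begin{proof}[Proof of Theorem \ref{morita}]
Let $k\ge2$. The map $p$ sends $\Z^{4k}$ isomorphically onto $U=\Hom(\Z^{2k},\Z^2)$. Apply Proposition \ref{first} with $s=2$, $m=2k$ and $d=1$. There is exactly one even datum of level one in $\Z^2$. Its submanifold is all of $X_2$, and $w_1,w_2$ is a basis of $(\Z^2)^*$. Hence $Z^n_1$ restricts to $\pm\vol$ on $U_\R/U$, and so $\langle Z^n_1,p_*\mu_k\rangle\neq0$. The class $\mu_1$ is known to be nonzero \cite{Mor,CoV}.
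\end{proof}

\noindent{\bf Remark 2 :} For $k=2$ this accounts for the class in $\HH^8(\SL_6(\Z);\Q)$ found by computer in \cite{EGS}. The condition $m\ge3$ is needed. When $n=4$, interchanging $A$ with the annihilator of $W$ reverses the coorientation, and so $Z^4_1=0$.

\subsection{Free Factors of Rank Three}
Let $n\ge6$ and $m=n-3$. Write $F_n=F_3*\langle x_1,\dots,x_m\rangle$ and put $S=\HH_1(F_3;\Z)$. Consider the automorphisms of $F_n$ which preserve $F_3$ and send each $x_i$ into $F_3\,x_i\,F_3$. Let $\Delta$ be their image in $\Out(F_n)$.

The subgroup $F_3$ is its own normalizer in $F_n$, and its centralizer is trivial. So there is a map of extensions
\begin{equation}\label{ext}
\begin{array}{ccccccccc}
1&\to&(F_3\times F_3)^m&\to&\Delta&\to&\Out(F_3)&\to&1\\
&&\downarrow&&\downarrow&&\downarrow\\
1&\to&U=S^m&\to&U\rtimes\GL_3(\Z)&\to&\GL_3(\Z)&\to&1 .
\end{array}
\end{equation}
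Here $(y_i,z_i)_{i=1}^m$ is the automorphism which fixes $F_3$ and sends $x_i$ to $y_i^{-1}x_iz_i$. Its image in $U$ is $([z_i]-[y_i])_{i=1}^m$.

\begin{proposition}\label{lift}
If a finite sum $\sum_dc_d\,p^*Z^n_d$ vanishes in $\HH^*(\Out(F_n))$ then $\sum_dc_dZ^3_d=0$.
\end{proposition}
\begin{proof}
Let $a\in\{2,3\}$ be the degree of $Z^3_d$, so that $Z^n_d$ has degree $a+2m$. Put $Z^r=\sum_dc_dZ^r_d$. By Proposition \ref{first}, the restriction of $Z^n$ to $U\rtimes\GL_3(\Z)$ has Hochschild--Serre filtration at least $a$. Its leading term, in $E^{a,2m}$, is $\pm\iota_*Z^3$.

The group $(F_3\times F_3)^m$ has cohomological dimension $2m$. In the spectral sequence for the top row of (\ref{ext}), no differential enters the row of degree $2m$. Hence
\[
E_\infty^{a,2m}\subset E_2^{a,2m}=\HH^a\bigl(\Out(F_3);(S_\R^*)^{\otimes2m}\bigr).
\]
As $p^*Z^n$ vanishes on $\Delta$, naturality shows that $Z^3$ has zero image in this group. The coefficient map involved is
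\begin{equation}\label{coeff}
\Sym^m\Lambda^2S_\R^*\stackrel{\iota}{\longrightarrow}\HH^{2m}(U)\longrightarrow\HH^{2m}\bigl((F_3\times F_3)^m\bigr)=(S_\R^*)^{\otimes2m}.
\end{equation}

Products of one-dimensional classes vanish on $F_3$. Therefore the pullback of $\alpha\wedge\beta\in\Lambda^2S_\R^*$ under $(y,z)\mapsto[z]-[y]$ is $-(\alpha\otimes\beta-\beta\otimes\alpha)$. It follows that (\ref{coeff}) is a nonzero multiple of the standard inclusion. This inclusion is equivariantly split, by antisymmetrizing each pair of factors and symmetrizing over the $m$ pairs.

Thus $p^*Z^3=0$ in $\HH^a(\Out(F_3);\Sym^m\Lambda^2S_\R^*)$. By Proposition \ref{transfer}, $Z^3=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{lift}, the span of the classes $p^*Z^n_d$ surjects onto the span of the classes $Z^3_d$. Now apply Corollary \ref{rank}. The rank of $p^*$ is the same over $\Q$ as over $\R$.
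\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For even $k$, we have $S_k\ne0$ when $k=12$ or $k\ge16$, and $\dim S_k\ge\lfloor k/12\rfloor-1$ \cite{Ser}. This gives the first statement.

The homotopy fiber of $B\Aut(F_n)\to B\Out(F_n)$ is a finite graph of Euler characteristic $1-n\neq0$. By the Becker--Gottlieb transfer \cite{BG}, the rational cohomology of $\Out(F_n)$ injects into that of $\Aut(F_n)$. Hence the dimension of $\HH^{2n-3}(\Aut(F_n);\Q)$ is unbounded over odd $n$, and that of $\HH^{2n-4}(\Aut(F_n);\Q)$ is unbounded over even $n$. These groups are finite-dimensional, so neither sequence is eventually constant.
\end{proof}

\noindent{\bf Example 1 :} The cusp form of weight $12$ gives $\HH^{23}(\Out(F_{13});\Q)\neq0$. It also shows that $\HH^{20}(\Out(F_{12});\Q)$ has dimension at least two, so that $\mu_5$ does not span the homology in its degree.

\end{document}
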